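\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\Tm}{T_{\rm max}}
\allowdisplaybreaks

\title{The critical sub-logistic damping in two-dimensional chemotaxis--Navier--Stokes systems: global boundedness and blow-up by collision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how weak a damping term $-g(n)$ can be and still prevent blow-up in
\[
\begin{cases}
n_t+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c)+rn-g(n),\\
u\cdot\nabla c=\Delta c-\alpha c+n,\\
u_t+u\cdot\nabla u=\Delta u-\nabla P+n\nabla\phi+f,\qquad \nabla\cdot u=0,
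\end{cases}
\]
in a bounded planar domain. If $g(s)\ge s^2e^{-o(\sqrt{\log s})}$, then all solutions are global and bounded, without any symmetry or smallness assumption, and there is a global attractor. This covers $s^2/\log^\eta s$ for every $\eta$. If $g(s)\le s^2e^{-a\sqrt{\log s}}$ for some $a>0$, however small, then finite-time blow-up occurs in a disc. The singularity is formed by the collision of $N$ aggregates of mass $8\pi$, with $N$ large when $a$ is small.
\end{abstract}

\noindent\textbf{\textit{Mathematics Subject Classification:}} 35B44, 35B45, 35K55, 35Q92, 92C17

\section{Introduction}

Cells that secrete a chemical and move up its gradient may aggregate without bound. In the model of Keller and Segel \cite{KS} with a rapidly diffusing signal,
\begin{equation}\label{KS}
n_t=\Delta n-\nabla\cdot(n\nabla c),\qquad 0=\Delta c-c+n,
\end{equation}
this can happen in the plane when the mass is large \cite{JL}. The singularities are point masses \cite{SS} of quantized weight \cite{Su,CLW}. The basic blow-up solutions concentrate on the length scale $\sqrt{T-t}\,e^{-\sqrt{|\log(T-t)|/2}}$ \cite{HV,RS}. Collisions of several aggregates were predicted by formal asymptotics in \cite{SSV}, and a collision of two was constructed in \cite{CGMN}.

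A degradation term $-g(n)$ opposes aggregation, and a recurring question is how weak it may be. In two dimensions any quadratic term prevents blow-up \cite{OTYM,TW}. Xiang \cite{X} showed that $g(s)=s^2/\log^\eta(s+e)$ suffices for $\eta<1$, and Le \cite{Le} reached $\eta=1$. There is a natural obstacle at this value. Crossing the density level $2^j$ in the parabolic time $2^{-j}$ costs a mass of order $j^{-\eta}$, and these costs are summable for $\eta>1$. In the other direction, blow-up despite superlinear degradation is known in dimension three and higher \cite{W11,W18,F21,LWZ}. The published planar examples known to us need a damping coefficient that vanishes at the blow-up point \cite{F20}. These works leave undecided the whole range from $s^{1+\varepsilon}$ to $s^2/\log^{1+\varepsilon}s$.

Le and Cheskidov \cite{LC} coupled a sub-logistic source with $\eta<1$ to the Navier--Stokes equations. For a parabolic signal equation and the sensitivity $\chi c^{-k}$, $0<k<1$, they obtained boundedness and an absorbing set. For an elliptic signal equation, Ahn and Hwang \cite{AH} have since shown that such a decaying sensitivity prevents blow-up with no damping at all. The strength of the damping is therefore decisive when the sensitivity is constant. We study this case, in a bounded domain $\Omega\subset\R^2$ with smooth boundary:
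\begin{equation}\label{1}
\begin{cases}
n_t+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c)+rn-g(n),\\
u\cdot\nabla c=\Delta c-\alpha c+n,\\
u_t+u\cdot\nabla u=\Delta u-\nabla P+n\nabla\phi+f,\qquad\nabla\cdot u=0,\\
\partial_\nu n=\partial_\nu c=0,\quad u=0\quad\text{on }\partial\Omega .
\end{cases}
\end{equation}
Positive constants in front of the taxis and production terms can be removed by rescaling $n$ and $c$.

\textbf{Main results.} We assume that $r\ge0$, $\alpha>0$, $\phi\in W^{2,\infty}(\Omega)$, $f\in C^1(\bar\Omega;\R^2)$, and
\[
g\in C^1([0,\infty)),\qquad g\ge0,\qquad g(0)=0 .
\]
The initial data $(n_0,u_0)$ lie in $\mathcal X=\{n\in C^0(\bar\Omega):n\ge0\}\times D(A^{3/4})$, where $A$ is the Stokes operator. We measure the damping by
\[
\overline a(g)=\limsup_{s\to\infty}\frac{\log(s^2/g(s))}{\sqrt{\log s}},\qquad
\underline a(g)=\liminf_{s\to\infty}\frac{\log(s^2/g(s))}{\sqrt{\log s}},
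\]
where the quotient is $+\infty$ if $g(s)=0$.

\begin{theorem}\label{thm1}
If $\overline a(g)\le0$, then every solution of \eqref{1} with data in $\mathcal X$ is global and classical, and
\[
\sup_{t>0}\big\{\|n(\cdot,t)\|_{L^\infty}+\|c(\cdot,t)\|_{W^{1,\infty}}+\|u(\cdot,t)\|_{L^\infty}\big\}<\infty .
\]
The solution semiflow has a compact absorbing set, and hence a global attractor, in $\mathcal X$.
\end{theorem}

The next result shows that the hypothesis is sharp.

\begin{theorem}\label{thm2}
Let $\Omega$ be a disc centred at $0$, let $\phi$ be constant, and let $f=0$, $u_0=0$. There is an absolute constant $C_0$ with the following property. If $N\ge3$ and $\underline a(g)>C_0e^{-N/6}$, then for some nonnegative $n_0\in C_c^\infty(\Omega)$ the solution blows up at a finite time $T$. Moreover,
\begin{equation}\label{profile}
(T-t)\,n(\sqrt{T-t}\,y,t)\,dy\ \rightharpoonup\ 8\pi\sum_{j=0}^{N-1}\delta_{2\sqrt{N-1}\,e^{2\pi ij/N}}\qquad\text{as }t\to T .
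\end{equation}
In particular, blow-up occurs whenever $\underline a(g)>0$.
\end{theorem}

\begin{remark}
If $\underline a(g)=\overline a(g)$, then $g$ prevents blow-up in all domains and for all data if and only if this number is at most zero. Thus $\mu s^2/\log^\eta(s+e)$ prevents blow-up for all $\mu,\eta>0$, while $\mu s^\kappa$ fails for all $1<\kappa<2$. The damping $s^2\exp(-a\log^\gamma(s+e))$, with $a,\gamma>0$, prevents blow-up exactly when $\gamma<\frac12$.
\end{remark}

\begin{remark}
For $g=0$, Theorem \ref{thm2} gives collisions of any number $N\ge3$ of aggregates in \eqref{KS}. We know of no earlier rigorous construction with $N\ge3$.
\end{remark}

\begin{remark}
The signal equation in \eqref{1} is elliptic. We do not settle the corresponding question for the fully parabolic system of \cite{LC}.
\end{remark}

\textbf{Challenges and main ideas.} Near a singularity the mass sits in aggregates of mass almost $8\pi$, and their collapse is driven by a small excess $\delta$. We show that the solution loses a mass of order at least $\delta/\log(1/\delta)$ on each dyadic scale. The tool is the test function $|z|^4\log|z|$, which needs neither symmetry nor closeness to a given profile. It follows that $\delta\le e^{-c\sqrt j}$ after $j$ scales. On the other hand, the damping removes a mass of order at least $g(s)/(s^2\delta)$ per scale, where $s$ is the current density. For $\overline a(g)\le0$ the two estimates are incompatible.

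The constant $c$ depends on the number of aggregates, and this is the source of Theorem \ref{thm2}. To escape from a contracting ring of $N$ aggregates, a cell must cross a potential barrier of height proportional to $N$. The excess mass then decays so slowly that the collapse outruns the damping.

Several tools come from earlier work. The symmetrized weak formulation, the reflection at the boundary and $\varepsilon$-regularity go back to Senba and Suzuki \cite{SS}. For $g=0$, the atomic structure of blow-up limits is in \cite{Su,CLW}; we need a quantitative version with damping. The polygonal configuration is suggested by \cite{SSV}, and Lemma \ref{density} adapts the symmetrization method of D\'iaz and Nagai \cite{DN}.

\textbf{Plan of the paper.} Section \ref{S2} contains local existence and some moment identities, and Section \ref{S3} the a priori estimates. Section \ref{S4} describes blow-up limits, and Section \ref{S5} proves the loss estimate. The ring of aggregates is analysed in Section \ref{S6}. The theorems are proved in Section \ref{S7}.

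\section{Preliminaries}\label{S2}

\begin{lemma}\label{local}
For data in $\mathcal X$ there is a unique maximal classical solution on $[0,\Tm)$, with $n,c\ge0$. It is continuous in $\mathcal X$ and depends continuously on the data on compact time intervals. If $\Tm<\infty$, then $n$ is unbounded. Moreover,
\begin{equation}\label{mass}
\int_\Omega n(\cdot,t)+\int_0^t\!\!\int_\Omega g(n)\le e^{rt}\int_\Omega n_0 .
\end{equation}
If $u\equiv0$ and $\Theta\ge\max\{\|n_0\|_\infty,2r\}$, then $n\le2\Theta$ for $t\le1/(4\Theta)$.
\end{lemma}

\begin{proof}
The local theory follows from the usual fixed point argument. See \cite[Lemma 2.1]{AH} for the system without source; the source is a locally Lipschitz perturbation. Integration over $\Omega$ gives \eqref{mass}. If $u\equiv0$, then $n_t\le\Delta n-\nabla c\cdot\nabla n+n^2+rn$, and we compare with $y'=y^2+ry$.
\end{proof}

For $\varphi\in C^{1,1}$ and a finite absolutely continuous measure $m$ on $\R^2=\mathbb C$, put
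\[
H_\varphi(z,z')=\frac{(\nabla\varphi(z)-\nabla\varphi(z'))\cdot(z-z')}{|z-z'|^2},\qquad
\G[\varphi;m]=\int\Delta\varphi\,dm-\frac1{4\pi}\iint H_\varphi\,dm\,dm .
\]
Then $|H_\varphi|\le\|D^2\varphi\|_\infty$. Symmetrization gives $\G[\varphi;m]=\int(\Delta\varphi+E[m]\cdot\nabla\varphi)\,dm$, where $E[m](z)=-\frac1{2\pi}\int\frac{z-z'}{|z-z'|^2}\,dm(z')$. We also write
\[
M=m(\R^2),\qquad I=\int|z|^2dm,\qquad W=\Big(\int|z|\,dm\Big)^2,\qquad Q=\iint q\,dm\,dm,
\]
where $q=(z\wedge z')^2/|z-z'|^2$ is the squared distance from $0$ to the line through $z$ and $z'$. Since $q\le\min\{|z|,|z'|\}^2$, we have $Q\le W\le MI$.

\begin{lemma}\label{alg}
Let $m$ be supported in the unit disc, and let $|M-8\pi|+|\int z\,dm|+I\le S\le1$. Then
\begin{align}
\G[|z|^2;m]&=M(8\pi-M)/(2\pi),\label{G2}\\
\G[|z|^4;m]&=\tfrac2\pi Q+O(S^2),\label{G4}\\
\G[|z|^4\log|z|;m]&=4I+\frac1\pi\iint q\log(|z||z'|)\,dm\,dm+O\big(\sqrt{IW}+S^{5/4}\big).\label{Glog}
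\end{align}
If $\nabla\varphi(0)=0$ and $|D^2\varphi|\le|z|^p$, then
\begin{equation}\label{Glin}
\G[\varphi;m]=\int\Big(\Delta\varphi-\frac{4z\cdot\nabla\varphi}{|z|^2}\Big)dm+
\begin{cases}O(W+S^2),&p=2,\\ O(S^{3/2}),&p=3.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{G2} is immediate. Write $a=|z|\ge a'=|z'|$. For any $\varphi$,
\[
\G[\varphi;m]=\frac1{4\pi}\iint\mathcal K\,dm\,dm+O\Big(S\int|\Delta\varphi|\,dm\Big),\qquad
\mathcal K=\frac{\Delta\varphi(z)+\Delta\varphi(z')}4-H_\varphi .
\]
Suppose that $\nabla\varphi=w(z)|z|^2z$, and put $w_\pm=\frac12(w(z)\pm w(z'))$. Using $(a^2-a'^2)^2=|z-z'|^2(|z+z'|^2-4q)$, we find
\[
H_\varphi=w_+(a^2+a'^2+z\cdot z'-2q)+w_-(a^2-a'^2)\Big(1+\frac{z\cdot z'}{|z-z'|^2}\Big).
\]
For $\varphi=|z|^4$ we have $w=4$ and $\mathcal K=8q-4z\cdot z'$, which gives \eqref{G4}. For $\varphi=|z|^4\log|z|$ we have $w=1+4\log|z|$ and $\Delta\varphi=4(w+1)|z|^2$, so
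\[
\mathcal K=a^2+a'^2+2w_+q-w_+z\cdot z'-w_-(a^2-a'^2)\frac{z\cdot z'}{|z-z'|^2} .
\]
The integral of $w_+z\cdot z'$ is $\int z\,dm\cdot\int wz\,dm=O(S^{5/4})$. The last term is at most $2aa'\frac{a+a'}{a-a'}\log\frac a{a'}\le Ca^{3/2}a'^{1/2}$ in modulus, so its integral is $O(\sqrt{IW})$. This proves \eqref{Glog}.

Finally, under the hypotheses of \eqref{Glin},
\[
|H_\varphi(z,z')-H_\varphi(z,0)-H_\varphi(z',0)|\le Ca^{p-1}a' .
\]
For $a'\ge a/2$, each of the three terms is $O(a^p)$. For $a'<a/2$, the left side is at most $C(|\nabla\varphi(z)|a'/a^2+|\nabla\varphi(z')|/a+a'^p)$. Integration gives \eqref{Glin}.
\end{proof}

\section{A Priori Estimates}\label{S3}

Write $c=c^0+c^1$, where $-\Delta c^0+\alpha c^0=n$ and $\partial_\nu c^0=0$. With $b=u+\nabla c^1$, which is tangent to $\partial\Omega$,
\[
n_t=\nabla\cdot(\nabla n-n\nabla c^0-nb)+rn-g(n).
\]

\begin{lemma}\label{drift}
If $g(s)\ge s^{3/2}$ for large $s$ and $T=\Tm<\infty$, then $\int_0^T\|b\|_\infty^4\,dt<\infty$.
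\end{lemma}

\begin{proof}
Let $p=\frac{24}{23}$. By \eqref{mass} and interpolation, $\|n\|_{4/3}^2+\|n\|_p^{12}\le C\int_\Omega n^{3/2}$ is integrable on $(0,T)$. The energy inequality gives $u\in L^\infty L^2\cap L^2H^1\subset L^4(\Omega\times(0,T))$. The $L^p$--$L^q$ estimates for the Stokes semigroup \cite{Gi} yield, for $t_0<t<T$,
\[
\|u(t)\|_\infty\le C(t_0)+C\int_{t_0}^t(t-s)^{-1/p}(1+\|n\|_p)\,ds+C\int_{t_0}^t(t-s)^{-3/4}\|u\|_4\|u\|_\infty\,ds .
\]
Convolution with $t^{-3/4}$ maps $L^3$ to $L^{12}$. Choosing $t_0$ so that $\|u\|_{L^4(\Omega\times(t_0,T))}$ is small, we absorb the last term and obtain $u\in L^{12}L^\infty$.

Testing the signal equation with $c$ gives $\|c\|_{H^1}\le C\|n\|_p$. Since $-\Delta c^1+\alpha c^1=-\nabla\cdot(uc)$, elliptic regularity gives, with $q=\frac{24}{11}>2$,
\[
\|\nabla c\|_q\le C(1+\|u\|_\infty)\|n\|_p,\qquad \|\nabla c^1\|_\infty\le C\|u\|_\infty\|\nabla c\|_q .
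\]
H\"older's inequality completes the proof.
\end{proof}

From now on we consider solutions on a time interval $[0,T)$, $T<\infty$, on which
\begin{equation}\label{H}
\int_\Omega n\le M_*,\qquad\int_0^T\|b\|_\infty^4\,dt\le M_* .
\end{equation}
Constants may depend on $M_*$.

\begin{lemma}\label{eps}
There are $\varepsilon_0,\varrho_0>0$ with the following property. Let $x_0\in\bar\Omega$, $\varrho\le\varrho_0$, and
\[
\int_{\Omega\cap B_\varrho(x_0)}n(\cdot,t)\le\varepsilon_0\qquad\text{for }(t_0-\varrho^2)_+\le t\le t_0 .
\]
Assume either that $t_0\ge\varrho^2$, or that $u\equiv0$ and $n_0\le\varrho^{-2}$. Then $n(x_0,t_0)\le16\varrho^{-2}$.
\end{lemma}

\begin{proof}
Let $D=\min\{\varrho-|x-x_0|,(t-t_0+\varrho^2)^{1/2}\}$. Maximize $D^2n$ over the part of the cylinder $\{D\ge0,\ t\le t_0\}$ in $\bar\Omega\times[0,t_0]$. Let $\Theta$ be the value of $n$ at a maximum point $(x_1,t_1)$, and suppose that $D^2\Theta>16$ there. Then $t_1\ge4/\Theta$; in the second case this follows from Lemma \ref{local}. On the backward cylinder of radius $2\Theta^{-1/2}$ at $(x_1,t_1)$ we have $n\le4\Theta$.

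The Neumann Green function satisfies $|\nabla_xG(x,x')|\le C/|x-x'|$. Hence $|\nabla c^0|\le C\Theta^{1/2}$ on the cylinder $Z$ of radius $\Theta^{-1/2}$. After $Z$ is rescaled to unit size, $n$ is thus a nonnegative subsolution of a no-flux problem whose drift is bounded in $L^4L^\infty$. The local boundedness estimate for such subsolutions (\cite{AS}, with reflection at the boundary) gives
\[
\Theta\le C\Big(\frac1{|Z|}\iint_Zn^2\Big)^{1/2}\le C\sqrt{\varepsilon_0}\,\Theta .
\]
This is false for small $\varepsilon_0$.
\end{proof}

We next localize near a point $x_0\in\bar\Omega$. If $x_0\in\Omega$, let $X=x-x_0$ and $h=1$. If $x_0\in\partial\Omega$, let $X$ be a conformal map, smooth up to the boundary, of a neighbourhood of $x_0$ in $\bar\Omega$ onto a half-disc $\{|X|<3d_0,\ X_2\ge0\}$. We normalize it by $X(x_0)=0$ and $h(x_0)=1$, where $h=|X'|^2$.

Let $\mu_t$ and $\gamma_t$ be the images of $n\,dx$ and $g(n)\,dx$, restricted to $B_{2d_0}$. In the boundary case we add their mirror images and extend $h$ and $c^0$ evenly. For small $d_0$, the function $h$ is Lipschitz with $\frac12\le h\le2$. We have $-\Delta c^0=\mu_t-\alpha c^0/h$, and $c^0$ is bounded in $L^4$. Hence $\nabla c^0-E[\mu_t]$ is bounded on $B_{d_0}$.

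Let $\varphi\in C^{1,1}_c(B_{d_0})$. Testing with $\varphi$, or with the sum of $\varphi$ and its mirror image, gives
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,d\mu_t=\int\big(h\Delta\varphi+(hE[\mu_t]+\tilde b)\cdot\nabla\varphi+r\varphi\big)d\mu_t-\int\varphi\,d\gamma_t ,
\end{equation}
where $|\tilde b|\le C(1+\|b\|_\infty)$. By symmetrization, the term containing $E$ is bounded by $C\,{\rm Lip}(h\nabla\varphi)$. The right side is therefore integrable in time, and $\mu_t$ has a vague limit $\mu_T$ on $B_{d_0}$ as $t\to T$.

\section{Blow-up limits}\label{S4}

Fix a chart as above. For each $k$ take a solution satisfying \eqref{H}, a point $X_k\to0$, a radius $R_k\to0$ and a time $t_k\in[6R_k^2,T]$. For $-6\le t\le0$ put
\[
\mu^k_t(B)=\mu_{t_k+R_k^2t}(X_k+R_kB),\qquad\gamma^k_t(B)=R_k^2\gamma_{t_k+R_k^2t}(X_k+R_kB).
\]
We call $(\mu^k)$ a \emph{blow-up sequence} if the space-time measures $\gamma^k=\gamma_t^k\,dt$ tend to zero on compact sets. For $\varphi$ supported in a fixed ball, \eqref{weak} and \eqref{H} give
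\begin{equation}\label{weakk}
\frac d{dt}\int\varphi\,d\mu^k_t=\G[\varphi;\mu^k_t]-\int\varphi\,d\gamma^k_t+O\big(\|\varphi\|_{C^{1,1}}e_k(t)\big),\qquad\int_{-6}^0e_k\le C(|X_k|+R_k^{1/2}).
\end{equation}
After passing to a subsequence, $\mu^k_t\to\mu^\infty_t$ vaguely and uniformly in $t$, and
\begin{equation}\label{lip}
\Big|\frac d{dt}\int\varphi\,d\mu^\infty_t\Big|\le C\|D^2\varphi\|_\infty .
\end{equation}
The set $\Sigma=\{(y,t):-6<t\le0,\ \mu_t^\infty(\{y\})\ge\varepsilon_0\}$ is relatively closed and has finite time slices $\Sigma_t$. By Lemma \ref{eps}, the densities of $\mu^k_t$, and hence the fields $E[\mu^k_t]$, are locally bounded off $\Sigma$, uniformly for large $k$.

\begin{lemma}\label{structure}
Assume that $\Sigma\subset B_\Lambda\times(-6,0]$ with $\Lambda\ge1$, and that $\mu_0^\infty$ is singular with respect to Lebesgue measure. Let $t_*\in(-6,0]$ and $\mathcal A=\{\Lambda<|y|<\Lambda+4\}$. Let $\ell_k\to0$ satisfy
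\[
|X_k|+R_k^{1/2}+\mu^k_0(\mathcal A)+\gamma^k(\mathcal A\times(-6,0))+\gamma^k(B_{\Lambda+4}\times(-6,t_*))\le C\ell_k .
\]
\begin{itemize}
\item[(i)] Let $\mathcal C$ be a compact subset of $(\bar B_{\Lambda+3}\times(-6,t_*))\setminus\Sigma$, or let $\mathcal C=\{\Lambda+1\le|y|\le\Lambda+3\}\times[-5,0]$. Then $\mu^k_t(\{y:(y,t)\in\mathcal C\})\le C\ell_k$ for all $t$ and large $k$.
\item[(ii)] Every open subinterval of $(-6,t_*)$ contains a compact interval $\J$ on which $\mu_t^\infty=8\pi\sum_j\delta_{y_j(t)}$, with distinct continuous $y_j$.
\item[(iii)] For each $j$ there is a fixed cutoff $\chi$, equal to $1$ near $y_j(\J)$ and isolating this atom, with the following property. Write $m_t=\chi\mu^k_t$ in the variable $z=y-p(t)$, where $p(t)$ is its barycentre. Then $|M'|\le e$, $|p'|\le C+e$, and for $\varphi=\varphi(z,t)$,
\begin{equation}\label{core}
\frac d{dt}\int\varphi\,dm=\int\varphi_t\,dm+\G[\varphi;m]+O\Big(\int(|z|+\sqrt I)|\nabla\varphi|\,dm+\|\varphi\|_{C^{1,1}(B_1)}e(t)\Big),
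\end{equation}
where $\int_\J e\le C\ell_k$.
\end{itemize}
\end{lemma}

Such $\ell_k$ exist, because a singular $\mu^\infty_0$ is carried by $\Sigma_0$.

\begin{proof}
(i) Let $\xi:[t_1,0]\to\R^2$ be a Lipschitz path whose graph avoids $\Sigma$, and let $\psi=(\varrho^2-|y-\xi(t)|^2)_+$ with $\varrho$ small. Then
\[
\Delta\psi^3=24\varrho^2\psi-36\psi^2,\qquad|\partial_t\psi^3|+|\nabla\psi^3|\le C\psi^2,
\]
and $E[\mu^k_t]$ is bounded on the support of $\psi$. The rescaled form of \eqref{weak} and Young's inequality give
\[
\frac d{dt}\int\psi^3d\mu^k_t\ge-C(1+e_k^2)\int\psi^3d\mu_t^k-\int\psi^3d\gamma^k_t,
\]
where we may take $e_k=|X_k|+R_k(1+\|b\|_\infty)$, which is bounded in $L^2(-6,0)$. Hence the mass near $\xi(t)$ is bounded by $C$ times the sum of the final mass and the absorption in the tube around the path.

In the second case of (i) we use constant paths. In the first, we join a given $(y,t)\in\mathcal C$ to the circle $|y|=\Lambda+2$ by a curve avoiding the finite set $\Sigma_t$. We traverse this curve in a very short time and then stay at its endpoint. Starting the path slightly before $t$, we cover a neighbourhood of $(y,t)$. Compactness of $\mathcal C$ gives (i).

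(ii), (iii) Since $\Lambda$ may be enlarged, (i) shows that $\mu_t^\infty$ is carried by $\Sigma_t$ for $t<t_*$. The number of its atoms is bounded and, by continuity in $t$, lower semicontinuous. It is therefore constant near a time at which it is maximal in the given interval. On a short interval $\J$ the atoms move continuously inside discs $B_{d/4}(\bar y_j)$, where $d\le\frac14$ and the discs $B_{3d}(\bar y_j)$ are disjoint.

Take $\chi$ supported in $B_d(\bar y_j)$ and equal to $1$ on $B_{d/2}(\bar y_j)$. By (i), the annulus $d/2\le|y-\bar y_j|\le3d$ has mass $O(\ell_k)$. The field $F$ generated by the mass outside $B_{3d}(\bar y_j)$ is uniformly Lipschitz on $B_d(\bar y_j)$. Thus
\[
\G[\chi\varphi;\mu^k_t]=\G[\varphi;m]+\int F\cdot\nabla\varphi\,dm+O(\ell_k\|\varphi\|_{C^{1,1}}).
\]
Taking $\varphi=1$ and $\varphi=y$ in \eqref{weakk} gives $M'=O(e)$ and $p'=F(p)+O(\sqrt I+e)$. Now \eqref{core} follows by the chain rule. In particular,
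\begin{equation}\label{virial}
I'=M(8\pi-M)/(2\pi)+O(I+e).
\end{equation}
As $k\to\infty$, we have $I\to0$ uniformly, while $M\ge\varepsilon_0/2$ varies by $O(\ell_k)$. Hence $M\to8\pi$.
\end{proof}

\begin{lemma}\label{rigid}
Let $(\mu^k)$ be a blow-up sequence, and let $m^k_t$ be measures that coincide with $\mu^k_t$ on each fixed ball for large $k$. Assume that, uniformly in $t$, their masses tend to $8\pi$ and their second moments are bounded, and that $\int y\,dm^k_0\to0$. Assume also that $Q[m^k_0]\to0$, or that $m_0^k(B_k)\to8\pi$ for some sets with $|B_k|\to0$. Then $W[m^k_0]\to0$.
\end{lemma}

\begin{proof}
Any limit $\mu^\infty_t$ has mass $8\pi$, and $\Sigma$ is bounded. The measure $\mu_0^\infty$ is singular. In the first case this holds because $q$ is continuous off the diagonal and positive almost everywhere. In the second it holds because the densities are locally bounded off $\Sigma_0$. By Lemma \ref{structure}(ii), $\mu_t^\infty$ is a single atom for times accumulating at $0$. So is $\mu_0^\infty$, by continuity, and this atom lies at the origin. The bound on the second moments gives the claim.
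\end{proof}

\section{Loss of mass near a blow-up point}\label{S5}

Let \eqref{H} hold, and suppose that $M_0=\mu_T(\{0\})>0$ in some chart. Define
\[
\omega(R)=R^{1/2}+\mu_T(B_R\setminus\{0\})+\int_{T-R^2}^T\gamma_t(B_R)\,dt .
\]
Apart from its first term, $\omega(R)$ is the mass that is left behind or destroyed near the singularity. By \eqref{mass}, $\omega(R)\to0$ as $R\to0$.

For any $R_k\to0$, the choice $X_k=0$, $t_k=T$ gives a blow-up sequence with $\mu_0^\infty=M_0\delta_0$. Applying \eqref{lip} to a bump of radius $|y|/2$ around $y$, we see that $\Sigma\subset B_\Lambda\times(-6,0]$ with $\Lambda\ge1$ independent of the sequence. Put
\[
\ell(R)=\omega((\Lambda+4)R)-\omega(R).
\]
Then Lemma \ref{structure} applies with $t_*=-1$ and $\ell_k=\ell(R_k)$.

\begin{lemma}\label{loss}
We have $M_0\in8\pi\mathbb N$. Every sequence $R_k\to0$ has a subsequence along which, for some $C>0$ and $S_k=C\ell_k\log(1/\ell_k)$,
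\begin{itemize}
\item[(a)] $\omega(R_k)\le S_k$;
\item[(b)] for all $t$ in a fixed interval $\J\subset(-6,-1)$, some disc in $B_{\Lambda+4}$ of radius $\sqrt{S_k}$ has $\mu_t^k$-mass at least $4\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\J=[t_0,t_2]\subset(-5,-1)$ from Lemma \ref{structure}, with midpoint $t_1$. Consider one of its atoms, if there are any, and the corresponding measure $m_t$. Drop the index $k$ and put
\[
S=\ell+\sup_\J\big(|M-8\pi|+I\big),
\]
so that $S\to0$. We claim that $S\le C\ell\log(1/\ell)$. Fix a nonzero $\zeta\in C_c^\infty((t_0,t_1))$ with $\zeta\ge0$.

\emph{Step 1.} Test \eqref{virial} with a smooth bump supported in $\{\zeta>0\}$. Since $M$ varies by $O(\ell)$, this gives $|M-8\pi|\le C(\ell+\int\zeta I)$. Gronwall's inequality in \eqref{virial} then gives
\begin{equation}\label{step1}
S\le C\Big(\ell+\int\zeta I\,dt\Big).
\end{equation}

\emph{Step 2.} Let $\psi=(|z|^2-(t-t_1)_+)_+$ and $\varphi=\psi^3$. Then
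\[
\varphi_t+\Delta\varphi-\frac{4z\cdot\nabla\varphi}{|z|^2}\ge(-3+36-24)\psi^2=9\psi^2,\qquad|z||\nabla\varphi|=6|z|^2\psi^2 .
\]
By Lemma \ref{structure}(i), $m_t(|z|\ge d')=O(\ell)$ for each fixed $d'>0$. With $d'$ small, \eqref{core} and \eqref{Glin} give
\[
\frac d{dt}\int\varphi\,dm\ge\int\psi^2dm-C(\ell+e+S^{3/2}).
\]
At time $t_2$ the function $\varphi$ vanishes near $z=0$, so its integral is $O(\ell)$. Therefore
\begin{equation}\label{step2}
\int_{t_0}^{t_1}\!\!\int|z|^4\,dm\,dt\le C(\ell+S^{3/2}).
\end{equation}

\emph{Step 3.} For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $k$,
\begin{equation}\label{step3}
W\le\varepsilon S+C_\varepsilon Q\qquad\text{on }\operatorname{supp}\zeta .
\end{equation}
Otherwise there are times at which $W>\varepsilon S$ and $Q/S\to0$. Rescale once more, by the length $\sqrt S$, around these times and the corresponding points $p$. During a time $6S$ the barycentre moves by $O(S)$, so Lemma \ref{rigid} applies. It gives $W/S\to0$, a contradiction.

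\emph{Step 4.} Let $L=2\log(1/S)$ and $\varphi=|z|^4(L+\log|z|)$. Since $q\le\min\{|z|,|z'|\}^2$, we have $q(L+\log(|z||z'|))\ge-S^2$. By \eqref{G4}, \eqref{Glog} and \eqref{step3}, for any $\varepsilon>0$ and large $k$,
\[
\G[\varphi;m]\ge4I+\frac L\pi Q-C\sqrt{IW}-CLS^{5/4}\ge4I-\varepsilon S\qquad\text{on }\operatorname{supp}\zeta .
\]
Moreover,
\[
|\varphi|+|z||\nabla\varphi|\le C(L|z|^4+S^2),\qquad|\nabla\varphi|\le CL|z|^2,\qquad\|\varphi\|_{C^{1,1}(B_1)}\le CL .
\]
We integrate \eqref{core} for $\zeta\varphi$ and use \eqref{step2}. This gives $\int\zeta I\le C\varepsilon S+CL(\ell+S^{3/2})$. For small $\varepsilon$, \eqref{step1} yields $S\le CL\ell\le C\ell\log(1/\ell)$, as claimed.

\emph{Step 5.} Let $N$ be the number of atoms. Take a cutoff $\chi$ equal to $1$ on $B_{\Lambda+1}$ and supported in $B_{\Lambda+3}$. The kernel $H_\chi$ vanishes unless one of its arguments lies in $\operatorname{supp}\nabla\chi$. By Lemma \ref{structure}(i), \eqref{weakk} and the claim,
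\[
\int\chi\,d\mu^k_0+\int_{t_0}^0\!\int\chi\,d\gamma^k_t\,dt=\int\chi\,d\mu^k_{t_0}+O(\ell)=8\pi N+O\big(\ell\log(1/\ell)\big).
\]
The left side tends to $M_0$, so $M_0=8\pi N$ and $N\ge1$. The left side is also at least $M_0+\omega(R_k)-R_k^{1/2}$, which proves (a). Statement (b) follows from $I\le S$ and Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{decay}
There is $c>0$ such that $\omega(R)\le\exp(-c\sqrt{\log(1/R)})$ for small $R$.
\end{lemma}

\begin{proof}
Lemma \ref{loss}(a) holds along a subsequence of every sequence. Hence $\omega\le C\ell\log(1/\ell)$ for all small $R$, with a single constant $C$. With $L(R)=\log(1/\omega(R))$ this implies $\ell\ge c\,\omega/L$, that is,
\[
\omega((\Lambda+4)R)\ge\omega(R)\big(1+c/L(R)\big).
\]
Thus $L(R)^2-L((\Lambda+4)R)^2\ge c'>0$. Iteration proves the lemma.
\end{proof}

\section{A contracting ring of aggregates}\label{S6}

In this section we are in the setting of Theorem \ref{thm2}, so $u\equiv0$ and $b\equiv0$. We fix $N\ge3$, and constants may depend on $N$ unless they are called absolute.

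\subsection{The barrier and the controlled regime}

Let $y_j=e^{2\pi ij/N}$ and $\lambda=2(N-1)$. In a frame contracting with the polygon, a cell in the field of $N$ point masses $8\pi$ has the generator
\[
\LL=\Delta+\Big(\lambda y-4\sum_j\frac{y-y_j}{|y-y_j|^2}\Big)\cdot\nabla=\Delta-\nabla\log\Psi\cdot\nabla,\qquad
\Psi=\frac{|y^N-1|^4}{N^4}\,e^{\lambda(1-|y|^2)/2}.
\]
Away from the vertices, $\LL\Psi=\Psi\Delta\log\Psi=-2\lambda\Psi$. Near $y=1$ we use $z=y-1$. There $\Psi=|z|^4(1+O(|z|))$,\[
\LL=\Delta-\frac{4z}{|z|^2}\cdot\nabla+v\cdot\nabla,\qquad v=\lambda z+\beta\bar z+O(|z|^2),\qquad\beta\in\R .
\]
The field $v$ has no constant term because $\sum_{j\ne0}(1-y_j)^{-1}=(N-1)/2$.

Fix a smooth radial $\chi_1$, independent of $N$, with $0\le\chi_1\le1$, $\chi_1=1$ for $|y|\le1.4$ and $\chi_1=0$ for $|y|\ge1.5$. On the annulus between these radii, $|y|^4e^{1-|y|^2}\ge e^{0.37}$ and $|\LL\chi_1|\le CN$. Hence
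\begin{equation}\label{barrier}
|\LL\chi_1|\le\varepsilon_N\Psi,\qquad\varepsilon_N:=C_1e^{-N/3},
\end{equation}
with an absolute constant $C_1$. We put $\theta=20\sqrt{\varepsilon_N}$ and assume that $\underline a(g)>8\theta$. This fixes $C_0$.

Let $\Psi_1\ge0$ be smooth and radial, equal to $0$ for $|y|\le3$ and to $1/|y|$ for $|y|\ge4$. Then $\LL\Psi_1\le-\frac\lambda2\Psi_1+C\Psi$. Adding a small positive multiple of $\Psi_1$ to $\Psi$, we obtain $\tilde\Psi$ with
\begin{equation}\label{super}
\LL\tilde\Psi\le-\tfrac\lambda2\tilde\Psi,\qquad\tilde\Psi\asymp\min\big\{\operatorname{dist}(y,\{y_j\})^4,\langle y\rangle^{-1}\big\}.
\end{equation}

Fix a radial $\zeta\in C_c^\infty(\R^2)$ with $\zeta\ge0$ and $\int\zeta=\int|x|^2\zeta=1$. Our initial data are
\[
n_0(x)=\frac{8\pi+\delta_*}{(\rho_*\xi)^2}\sum_j\zeta\Big(\frac{x-\rho_*y_j}{\rho_*\xi}\Big),\qquad\xi^2\asymp\delta_* .
\]
Here $\delta_*$ is small, $\rho_*$ is small in terms of $\delta_*$, and $\xi$ is a shooting parameter. The symbol $o(1)$ refers to $\delta_*\to0$, uniformly in $\rho_*$, $\xi$ and time. By uniqueness, the solution has the symmetries of the polygon.

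Choose $d\le\frac1{10}$ such that the discs $B_{3d}(y_j)$ are disjoint. Let $\chi(z)$ be a radial cutoff supported in $B_d$ and equal to $1$ on $B_{d/2}$. Let $\chi_0(x)$ be a fixed radial cutoff supported in $B_{d_0}$ and equal to $1$ near $0$. For a radius $\rho(t)$, let $\mu$ be the image of $\chi_0n\,dx$ under $y=x/\rho$. Let $m$ be its restriction to $\{|z|<2d\}$, with moments $M,I,W,Q$. We determine $\rho$ by
\begin{equation}\label{centre}
\int\chi z\,dm=0,\qquad\rho(0)=\rho_* .
\end{equation}
The imaginary part of this condition holds by symmetry. Put
\[
\delta=\frac1N\int\chi_1\,d\mu-8\pi,\qquad K=\frac1N\int\tilde\Psi\,d\mu,\qquad L=\log\frac1\delta,\qquad\tau=\log\frac1{\rho^2}.
\]
A prime now denotes differentiation in $s$, where $ds=dt/\rho^2$, and $\tilde\lambda=-\rho'/\rho$.

With $c_N=1/(\lambda+|\beta|)$, we call the solution \emph{controlled} on $[0,t_1]$ if $t_1\le\rho_*^2$ and, throughout this interval, $\delta>0$ and
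\begin{equation}\label{control}
\tfrac12c_N\delta\le I\le2\delta,\qquad K\le\frac{150\,\delta}L,\qquad L\le\theta\sqrt\tau,\qquad n\le\rho^{-2}e^{5\theta\sqrt\tau}.
\end{equation}
All lemmas of this section concern controlled solutions with $\delta_*$ small.

By \eqref{mass}, the total mass is at most $N(8\pi+2\delta_*)$, so $\delta\le2\delta_*$ and $K=o(\delta)$. By \eqref{super} and \eqref{centre},
\begin{equation}\label{moments}
M=8\pi+\delta+O(K),\qquad\Big|\int z\,dm\Big|+\int|z|^4dm=O(K),\qquad\int|z|^3dm=o(\delta).
\end{equation}
Thus Lemma \ref{alg} applies with $S=C\delta$. The derivative of the left side of \eqref{centre} with respect to $\log\rho$ is $-8\pi+o(1)$. So $\rho$ is a $C^1$ function of $t$ and depends continuously on $\xi$.

\begin{lemma}\label{formulas}
We have $\tilde\lambda=\lambda+O(\delta)$. For a fixed $\varphi\in C^{1,1}_c(\{|z|<d\})$,
\begin{equation}\label{in}
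\Big(\int\varphi\,dm\Big)'=\G[\varphi;m]+\int(v+O(\delta))\cdot\nabla\varphi\,dm+O(\delta^3).
\end{equation}
If $\nabla\varphi=0$ on all discs $B_{d/2}(y_j)$ and $|D^i\varphi|\le C\langle y\rangle^{-1-i}$ for $i\le2$, then
\begin{equation}\label{out}
\Big(\int\varphi\,d\mu\Big)'=\int\LL\varphi\,d\mu+O(\delta^2).
\end{equation}
Consequently,
\begin{equation}\label{dK}
|\delta'|\le\varepsilon_NK+O(\delta^2),\qquad K'\le-\tfrac\lambda2K+Q+O(\delta^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}
For either type of $\varphi$, testing \eqref{weak} with $\chi_0(x)\varphi(x/\rho)$ gives
\[
\Big(\int\varphi\,d\mu\Big)'=\G[\varphi;\mu]+\tilde\lambda\int y\cdot\nabla\varphi\,d\mu+O\Big(\rho+\rho^2\int_\Omega g(n)\Big).
\]
For large $\sigma$ we have $g(\sigma)/\sigma\le\sigma e^{-8\theta\sqrt{\log\sigma}}$, and the right side is increasing. By \eqref{control}, the error term is therefore $O(e^{-3\theta\sqrt\tau})=O(\delta^3)$.

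By \eqref{moments} and Taylor's formula, each aggregate generates the field of a point mass $8\pi$, up to $O(\delta)$, at any fixed distance from it. Outside the discs $B_{d/4}(y_j)$, the integral of $\langle y\rangle^{-1}$ with respect to $\mu$ is $O(K)$. This proves \eqref{in} with $v+(\tilde\lambda-\lambda)y$ in place of $v$. For $\varphi=\chi\operatorname{Re}z$ the left side vanishes, while $\G[\varphi;m]$ and $\int v\cdot\nabla\varphi\,dm$ are $O(\delta)$. Hence $\tilde\lambda=\lambda+O(\delta)$, and \eqref{in} follows.

For \eqref{out}, split $\mu$ into its parts inside and outside the discs $B_{d/4}(y_j)$. Pairs of inner points do not contribute. Mixed pairs give the drift of $\LL$ up to an error $O(\delta K)$. Outer pairs contribute $O(K^2)$, since $|H_\varphi(y,y')|\le C\langle y\rangle^{-1}\langle y'\rangle^{-1}$.

The bound on $\delta'$ follows from \eqref{out} and \eqref{barrier}. Next, $\chi\Psi=|z|^4+\varphi_1$ with $|D^2\varphi_1|\le C|z|^3$, and $\Delta-4|z|^{-2}z\cdot\nabla$ annihilates $|z|^4$. So \eqref{in}, \eqref{G4} and \eqref{Glin} give
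\[
\Big(\int\chi\Psi\,dm\Big)'=\frac2\pi Q+\int\LL(\chi\Psi)\,dm+O(\delta^{3/2}).
\]
We sum over the vertices, apply \eqref{out} to the rest of $\tilde\Psi$, and use \eqref{super}.
\end{proof}

\subsection{A bound for the density}

\begin{lemma}\label{spread}
\begin{itemize}
\item[(a)] There is $\Lambda$ such that $n\le C/(\delta\rho^2)$ at distance at least $\Lambda\sqrt\delta\rho$ from the points $\rho y_j$.
\item[(b)] For each $\varepsilon>0$ there is $C_\varepsilon$ such that $W\le\varepsilon\delta+C_\varepsilon Q$ if $\delta_*$ is small.
\item[(c)] Every set $B$ with $|B|\le\delta^2$ satisfies $m(B)\le8\pi-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R=c_1\sqrt\delta\rho$ with a small constant $c_1$. Over a time interval of length $6R^2$, Lemma \ref{formulas} shows that $\delta$ and $\rho$ change by factors $1+o(1)$ and that the vertices move by $o(R)$. If $t<6R^2$, then $n\le R^{-2}$ on $[0,t]$ by Lemma \ref{local}, provided that $c_1$ is small.

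The mass at distance more than $\frac12\Lambda\sqrt\delta\rho$ from the vertices is at most $C\Lambda^{-2}+o(1)$. So (a) follows from Lemma \ref{eps}.

Suppose that (b) or (c) fails along a sequence with $\delta_*\to0$. Then either $Q=o(\delta)$ and $W>\varepsilon\delta$, or $m(B)>8\pi-\delta$ with $|B|\le\delta^2$. Rescale by the length $R$ around the vertex $\rho(t)$, at the time $t$ in question. If $t<6R^2$, the rescaled measures have bounded densities, bounded second moments and masses tending to $8\pi$. This excludes both alternatives. Otherwise we obtain a blow-up sequence, and Lemma \ref{rigid} gives $W=o(\delta)$. This proves (b).

In case (c), the complement of $B$ has $m$-mass $O(\delta)$. By (a), so does $B\cap\{|z|>\Lambda\sqrt\delta\}$. Hence $m(|z|>\Lambda\sqrt\delta)=O(\delta)$, and
\[
I\le\Lambda\sqrt{\delta W}+C\sqrt{\delta K}=o(\delta).
\]
This contradicts \eqref{control}.
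\end{proof}

\begin{lemma}\label{density}
We have $n\le C\rho^{-2}e^{4\theta\sqrt\tau}$.
\end{lemma}

\begin{proof}
Fix a time $t_1$, and put $\delta_1=e^{-\theta\sqrt{\tau(t_1)}}$, $\rho_1=\rho(t_1)$ and $\kappa_1=30(\delta_1\rho_1)^{-2}$. On $[0,t_1]$ we have $\delta\ge\delta_1$ and $\rho\ge\rho_1$. By Lemma \ref{spread}(a), for $\kappa\ge\kappa_1$ the set $\{n>\kappa\}$ consists of $N$ congruent parts, compactly contained in the discs $B_{d\rho}(\rho y_j)$. Each part has area at most $\delta^2\rho^2$. Let
\[
Y(\kappa,t)=\frac1N\int_\Omega(n-\kappa)_+ .
\]
Then $Y(\kappa,0)=0$ for $\kappa\ge\kappa_1$, and Lemma \ref{spread}(c) gives $Y(\kappa_1,t)\le8\pi-\delta_1$.

Put $\eta=\delta_1/100$ and $F(\sigma)=(1-\eta)/(1+(\sigma_0/\sigma)^{1-\eta})$. Then
\[
\sigma F_\sigma=F(1-\eta-F),\qquad\sigma F_{\sigma\sigma}=-(\eta+2F)F_\sigma ,
\]
and $F_\sigma$ decreases from $\infty$ to $0$. Let $\bar Y(\kappa)=\max_{\sigma>0}(8\pi F(\sigma)-4\pi\kappa\sigma)$. At the maximum point,
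\[
\kappa=2F_\sigma,\qquad\bar Y=8\pi F(F+\eta)>0,\qquad\bar Y_\kappa=-4\pi\sigma,\qquad\bar Y_{\kappa\kappa}=-2\pi/F_{\sigma\sigma}.
\]
Choose $\sigma_0$ so that $F=1-2\eta$ when $\kappa=\kappa_1$. Then $\sigma_0\asymp\eta^2/\kappa_1$ and $\bar Y(\kappa_1)>8\pi-\delta_1$.

We claim that $Y<\bar Y$ for $\kappa\ge\kappa_1$ and $t\le t_1$. Otherwise there is a first contact at some $\kappa>\kappa_1$ and $t>0$. Work in one disc, and let $U=\{n>\kappa\}$. The convex function $Y(\cdot,t)$ is touched from above by $\bar Y$. Therefore $|\{n=\kappa\}|=0$, $|U|=4\pi\sigma$ and $\int_Un=8\pi F$. The second order expansion at the contact point also gives
\[
\liminf_{\varepsilon\to0}\frac{|U_\varepsilon|}\varepsilon\le\bar Y_{\kappa\kappa},\qquad U_\varepsilon=\{\kappa<n<\kappa+\varepsilon\}.
\]
By the coarea formula and the isoperimetric inequality, $\int_{U_\varepsilon}|\nabla n|\ge\varepsilon(\sqrt{4\pi|U|}-o(1))$ as $\varepsilon\to0$. The Cauchy--Schwarz inequality now gives
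\[
\int_U\Delta n=-\lim_{\varepsilon\to0}\frac1\varepsilon\int_{U_\varepsilon}|\nabla n|^2\le-\frac{4\pi|U|}{\bar Y_{\kappa\kappa}}=8\pi\sigma F_{\sigma\sigma}.
\]
Also $-\int_U\nabla\cdot(n\nabla c)=-\kappa\int_U\Delta c\le\kappa\int_Un$. Hence
\[
0\le Y_t=\int_Un_t\le8\pi\big(\sigma F_{\sigma\sigma}+(2F_\sigma+r)F\big)=8\pi(rF-\eta\kappa/2).
\]
The right side is negative because $\eta\kappa_1$ is large. This proves the claim.

Now take the level $\kappa_2$ at which $F$ equals a small constant, chosen so that $N\bar Y(\kappa_2)\le\varepsilon_0/2$. Then $\kappa_2\le C/\sigma_0\le C\delta_1^{-4}\rho_1^{-2}$. On $[0,t_1]$, every disc whose radius is a small multiple of $\kappa_2^{-1/2}$ has mass at most $\varepsilon_0$. Lemma \ref{eps} gives $n(\cdot,t_1)\le C\kappa_2$.
\end{proof}

\subsection{Slow decay of the excess mass}

\begin{lemma}\label{slow}
We have $K\le147\,\delta/L$ and $L<\theta\sqrt\tau$.
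\end{lemma}

\begin{proof}
Let $J=\int\chi|z|^4\log|z|\,dm$, so that $J=o(\delta)$. Removing the cutoff changes $\G$ by $O(K)$, and the drift term in \eqref{in} is $o(\delta)$. Pairs with $|z||z'|\ge\delta^{1/4}$ contribute at most $\delta^{-1/4}I^2$ to $Q$. For all other pairs, $\log(|z||z'|)\le-L/4$. Thus \eqref{Glog} and Lemma \ref{spread}(b) give
\[
J'\le4I-\frac L{4\pi}Q+C\sqrt{IW}+o(\delta)\le9\delta-\frac L{16}Q .
\]
Put $k=K/\delta$ and $j=J/\delta$. By \eqref{dK}, $L'=o(1)$. Since $\lambda\ge4$,
\[
k'\le-k+\frac Q\delta+O(\delta^{1/2}),\qquad j'\le9-\frac{LQ}{16\delta}+o(1).
\]
Consequently,
\[
(Lk+16j)'\le-Lk+145\le-(Lk+16j)+146 .
\]
Initially $K=O(\delta_*^2)$, so $Lk+16j=o(1)$. Hence $Lk\le147$.

By \eqref{dK} again, $(L^2)'\le300\,\varepsilon_N<\theta^2$, while $\tau'=2\tilde\lambda\ge1$. Since $L<\theta\sqrt\tau$ initially when $\rho_*$ is small, this inequality persists.
\end{proof}

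It remains to keep $I$ comparable to $\delta$. With a constant $C_*$ to be chosen, define
\[
X_-=\int\chi|z|^2dm-c_N\delta,\qquad X_+=\delta-\int\chi|z|^2\Big(1+\frac\beta2\operatorname{Re}z^2+C_*|z|^2\Big)dm .
\]
Both integrals equal $I+o(\delta)$. So $X_\pm\ge0$ implies the first condition in \eqref{control} with strict inequalities. Since $c_N\le\frac14$, the functions $X_+$ and $X_-$ cannot vanish together.

\begin{lemma}\label{exit}
One can choose $C_*$ so that, for small $\delta_*$, we have $X_-'<0$ whenever $X_-=0$, and $X_+'<0$ whenever $X_+=0$.
\end{lemma}

\begin{proof}
Let $Z=\int\operatorname{Re}z^2\,dm$. By \eqref{in}, \eqref{moments} and Lemma \ref{alg},
\begin{align*}
\Big(\int\chi|z|^2dm\Big)'&=-4\delta+2\lambda I+2\beta Z+o(\delta),\\
\Big(\int\chi|z|^2\operatorname{Re}z^2\,dm\Big)'&=-4Z+O(W)+o(\delta),\\
\Big(\int\chi|z|^4dm\Big)'&=\frac2\pi Q+o(\delta).
\end{align*}
Also $\delta'=o(\delta)$ and $|Z|\le I$. If $X_-=0$, then $X_-'\le-2\delta+o(\delta)<0$. In $X_+'$ the terms containing $Z$ cancel. By Lemma \ref{spread}(b) we can choose $C_*$ so that
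\[
X_+'\le4\delta-2\lambda I+CW-\tfrac2\pi C_*Q+o(\delta)\le5\delta-2\lambda I .
\]
If $X_+=0$, then $I=\delta+o(\delta)$, and the right side is negative because $\lambda\ge4$.
\end{proof}

\section{Proof of the main results}\label{S7}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Global existence.} Suppose that $T=\Tm<\infty$. By \eqref{mass} and Lemma \ref{drift}, condition \eqref{H} holds. If $\mu_T(\{0\})=0$ in the chart at every point of $\bar\Omega$, then Lemma \ref{eps} and compactness bound $n$, contrary to Lemma \ref{local}. So Section \ref{S5} applies at some point.

Fix $a>0$. If a set of small area $\sigma$ carries mass at least $2$, then at least mass $1$ lies where $n\ge1/\sigma$. Since $g(s)/s\ge se^{-a\sqrt{\log s}}$ for large $s$, the integral of $g(n)$ over this set is at least $\sigma^{-1}e^{-a\sqrt{\log(1/\sigma)}}$.

We apply this to the discs in Lemma \ref{loss}(b), with $\sigma=CS_kR_k^2\ge R_k^3$, and integrate over a time interval of length $|\J|R_k^2$. The resulting absorption is part of $\ell_k$, so
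\[
\ell_k\ge\frac c{S_k}\exp\big(-a\sqrt{3\log(1/R_k)}\big).
\]
Since $S_k\to0$, Lemma \ref{decay} and $\ell_k\le\omega((\Lambda+4)R_k)$ contradict this inequality when $a$ is small. Hence $\Tm=\infty$.

\emph{Boundedness.} We have
\[
\frac d{dt}\int_\Omega n+\int_\Omega n+\frac12\int_\Omega n^{3/2}\le C,\qquad\frac d{dt}\|u\|_2^2+\|\nabla u\|_2^2\le C(1+\|n\|_{4/3}^2).
\]
Let $y=\int_\Omega n^{3/2}+\|\nabla u\|_2^2$. It follows that every interval $(t,t+1)$ with $t$ large contains a time $t_*$ at which $y\le C_2$. Here $C_2$ is independent of the data, and the threshold for $t$ is uniform on bounded sets of data.

As in Lemma \ref{drift}, $\|\nabla c\|_6\le C\|n\|_{3/2}(1+\|\nabla u\|_2)$. Test the first equation with $n^{1/2}$ and the fluid equation with $Au$, and discard the damping. The Gagliardo--Nirenberg inequality gives $y'\le C(1+y)^p$ for some $p$. So $y$ and $\|\nabla c\|_6$ are bounded on $[t_*,t_*+t_0]$, where $t_0\in(0,1)$ is independent of the data. Moser iteration, the smoothing of the Stokes semigroup and parabolic H\"older estimates then bound $(n,u)(t_*+t_0)$ in $C^\vartheta(\bar\Omega)\times D(A^{7/8})$ for some $\vartheta>0$. This point therefore lies in a fixed compact set $\mathcal C\subset\mathcal X$.

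All solutions are global and depend continuously on their data. Hence the image of $[0,2]\times\mathcal C$ under the semiflow is compact, and it is absorbing. Its $\omega$-limit set is the global attractor. The bounds for $n$ and $u$ follow, and elliptic regularity gives the bound for $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
At $t=0$ we have $\delta=\delta_*$ and $I=(8\pi+\delta_*)\xi^2$. The function $X_-$ increases with $\xi$, and $X_+$ decreases. Let $\xi_-<\xi_+$ be their zeros. For $\xi\in[\xi_-,\xi_+]$, all conditions in \eqref{control} hold strictly at $t=0$. Let $t_\xi$ be the supremum of the times $t<\Tm$ such that the solution is controlled and $X_\pm\ge0$ on $[0,t]$. Since $(\rho^2)_t=-2\tilde\lambda\le-\lambda$, we have $t_\xi\le\rho_*^2/\lambda$.

Suppose that $t_\xi<\Tm$ for every $\xi$. Then $\rho(t_\xi)>0$, because $n$ is bounded up to $t_\xi$ and a disc of radius $2d\rho$ carries mass close to $8\pi$. By Lemmas \ref{density} and \ref{slow}, all conditions in \eqref{control} hold strictly at $t_\xi$. Hence exactly one of $X_\pm$ vanishes at $t_\xi$. By Lemma \ref{exit}, it crosses zero transversally, and neither function vanishes in $(0,t_\xi)$. By continuous dependence, the function that vanishes is locally constant in $\xi$. But it is $X_-$ for $\xi=\xi_-$ and $X_+$ for $\xi=\xi_+$, a contradiction.

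So $t_\xi=\Tm=:T<\infty$ for some $\xi$, and this solution blows up. The last bound in \eqref{control} forces $\rho(t)\to0$ as $t\to T$. Since $\delta>0$, the mass $M_0$ that concentrates at the origin satisfies $8\pi N\le M_0\le N(8\pi+2\delta_*)$. Lemma \ref{loss} gives $M_0=8\pi N$ for small $\delta_*$. It follows that $\delta\to0$. Therefore $I\to0$, $K\to0$ and
\[
\frac{\rho^2}{T-t}\to2\lambda=4(N-1),
\]
which proves \eqref{profile}.
\end{proof}

\end{document}
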